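\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Manifolds of pointwise pinched sectional curvature\\ are flat or compact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete Riemannian manifold of dimension at least three whose sectional curvatures are non-negative and pointwise $\delta$-pinched, for an arbitrary $\delta>0$, is flat or compact. The proof combines the contracted Bianchi identity with a local Ricci flow, which is controlled by Flower's sharp local maximum principle.
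\end{abstract}

\section{Introduction}

A \emph{Ricci flow} is a smooth family of Riemannian metrics solving
\[
\partial_tg(t)=-2\Ric(g(t)).
\]
On a noncompact manifold of unbounded curvature, such flows are built and estimated by local methods, notably the maximum principle of Lee--Tam \cite{LTam} and its sharp form due to Flower \cite{Fl}.

A central application of these methods is the pinching problem, which asks for a scale-invariant Bonnet--Myers theorem. Hamilton \cite{Ha} proved that a complete convex hypersurface of Euclidean space with positive, pointwise pinched second fundamental form is compact. His intrinsic conjecture, that a complete Ricci pinched three-manifold is flat or compact, was settled through work of Chen--Zhu \cite{CZ}, Lott \cite{Lo}, Deruelle--Schulze--Simon \cite{DSS} and Lee--Topping \cite{LT3}. In higher dimensions, results of Chen--Zhu \cite{CZ}, Ni--Wu \cite{NW}, Brendle--Schoen \cite{BS} and Lee--Topping \cite{LTn} led to the following. We write $R$ for the scalar curvature and $\mathcal I$ for the curvature tensor of the unit sphere.

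\begin{theorem}[Deruelle--Lee--Schulze--Simon--Topping \cite{DLSST}]\label{T:PIC1}
Let $(M^n,g)$, $n\ge3$, be complete with $R\geq0$, and suppose that $\Rm-\eps R\,\mathcal I$ is weakly PIC1 for some $\eps>0$. Then $(M,g)$ is flat or compact.
\end{theorem}

The classical pinching condition, however, concerns sectional curvature.

\begin{definition}
Let $\delta\in(0,1]$. A Riemannian manifold is \emph{pointwise $\delta$-pinched} if, at every point $x$, any two planes $\Pi,\Pi'\subset T_xM$ satisfy $\sec(\Pi)\ge\delta\sec(\Pi')\ge0$.
\end{definition}

Theorem \ref{T:PIC1} applies to such manifolds when $n=3$ or $\delta>1/4$. It does not cover $n\geq4$ and $\delta\le1/4$, as the curvature tensor of $\mathbb{CP}^2$ shows. The obstacle is that the earlier proofs need a condition that is preserved by Ricci flow, and for $n\ge4$ even non-negativity of sectional curvature is not preserved. In this paper we treat every value of $\delta$.

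\begin{theorem}\label{T:main}
Let $(M^n,g)$, $n\ge3$, be a complete connected Riemannian manifold which is pointwise $\delta$-pinched for some $\delta>0$. Then $(M,g)$ is flat or compact.
\end{theorem}

\begin{remark}
Nothing is assumed about curvature bounds, injectivity radius or volume growth. As far as we know, the result is new for all $n\ge4$ and $\delta\le1/4$. Neither of Theorems \ref{T:PIC1} and \ref{T:main} contains the other.
\end{remark}

\begin{remark}
We do not treat Ricci pinched manifolds of non-negative sectional curvature. The pinching of \emph{sectional} curvature is needed for the lower bound in \eqref{E:E}, and in Step 3 of \S\ref{S:main}.
\end{remark}

The theorem is false for $n=2$, where every convex surface is $1$-pinched. Nor can $\delta$ be allowed to decay like $(\log r)^{-2}$, where $r$ is the distance from a point. Indeed, consider $dr^2+\psi(r)^2g_{S^{n-1}}$ on $\R^n$, with $\psi(0)=0$ and $\psi'=\sqrt{1-y(\psi)}$. Here $y$ is smooth, $y'>0$ on $(0,\infty)$, $y(\psi)=\psi^2$ near $0$, and $y(\psi)=\frac12e^{-1/\log\psi}$ for large $\psi$. This metric is complete. Its radial and tangential curvatures $y'/(2\psi)$ and $y/\psi^2$ are positive, and far out their ratio is $\frac12(\log\psi)^{-2}$.

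Our starting point is that pinching makes the Einstein tensor uniformly elliptic. As this tensor is divergence free, the scalar curvature solves the adjoint of a uniformly elliptic equation in nondivergence form, so it cannot concentrate on sets of small volume. In an almost Euclidean region, the same identity forces the scale-invariant average of $R$ over a ball to decay like a power of the radius. This decay lets us run Ricci flow near infinity for a time comparable to the squared distance from a base point, without preserving any curvature condition. The smoothed metric is then ruled out by theorems of Fukaya and Petrunin--Tuschmann.

Several ingredients have precedents. Lemmas \ref{L:doubling} and \ref{L:ABP} adapt the theory of adjoint solutions of Bauman \cite{Ba} and Fabes--Stroock \cite{FS}, using Cabr\'e's form of the Alexandrov--Bakelman--Pucci method \cite{Ca}. Lemma \ref{L:growth} is a Riemannian relative of the monotonicity behind Ni's K\"ahler gap theorem \cite{Ni}, and its test function is of a kind familiar from Alexandrov geometry. Our flow is built by the iteration of Hochard \cite{Ho} and Simon--Topping \cite{ST}. Comparison with a Dirichlet solution is used as in \cite{LTam}, and integral smallness conditions like that of Theorem \ref{T:flow} were used for smoothing by Chan--Lee \cite{CL}.

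In \S\ref{S:measure} we study the measure $R\,d\mathrm{vol}$, and in \S\ref{S:existing} we state the results that we quote. The flow is constructed in \S\ref{S:flow}, and Theorem \ref{T:main} is proved in \S\ref{S:main}.

\subsection{AI usage}
This paper was written by an AI system.

\section{The curvature measure}\label{S:measure}

From now on $(M^n,g)$, $n\ge3$, is complete, connected and noncompact, and
\begin{equation}\label{E:pinch}
\sec\ge\eps R\ge0
\end{equation}
for some $\eps\in(0,1/6]$. A pointwise $\delta$-pinched metric satisfies this with $\eps=\delta/(n(n-1))$. Note that $|\Rm|\le C(n)R$. Unless indicated otherwise, balls $B(x,r)$, distances $d$ and volumes $|Z|$ refer to $g$, and constants $C,c,N$ depend only on $n$ and $\eps$.

Let $E=\frac12Rg-\Ric$. In an orthonormal frame, $E(e_1,e_1)=\sum_{2\le i<j}\sec(e_i,e_j)$. By \eqref{E:pinch} and the contracted Bianchi identity,
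\begin{equation}\label{E:E}
\eps Rg\le E\le\big(\tfrac12-\eps\big)Rg,\qquad \tr E=\tfrac{n-2}{2}R,\qquad \dv E=0 .
\end{equation}
In particular $u\mapsto\langle E,\nabla^2u\rangle$ is formally self-adjoint. The distributional Hessian of a semiconvex function $\phi$ is a measure with non-negative singular part. We write $\nabla^2\phi$ for its absolutely continuous part. If $\phi$ has compact support, and $u\ge0$ is smooth near that support, it follows that
\begin{equation}\label{E:adjoint}
\int u\,\langle E,\nabla^2\phi\rangle\le\int\phi\,\langle E,\nabla^2u\rangle .
\end{equation}
The same holds with $E+\sigma g$ in place of $E$, for a constant $\sigma>0$.

Write $d\mu=R\,d\mathrm{vol}$, and set
\[
w(x,t)=\fint_{B(x,\sqrt t)}R,\qquad \theta(x,r)=r^2w(x,r^2),\qquad \K(x,r)=\int_0^{r^2}w(x,t)\,dt .
\]
The last two quantities are scale invariant.

\begin{lemma}\label{L:doubling}
For all $x$ and $r$ we have $\mu(B(x,2r))\le C\mu(B(x,r))$. Moreover,
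\begin{align}
w(y,s)&\le C(\Lambda^2t/s)^N\,w(x,t)&&\text{if }\Lambda\ge1,\ d(x,y)\le\Lambda\sqrt t,\ 0<s\le t,\label{E:w}\\
\theta(x,r)&\le C\,\K(x,r),\label{E:thetaK}\\
\int_{B(x,r)}w(\cdot,s)^i&\le C\int_{B(x,r+\sqrt s)}w(\cdot,s)^{i-1}\,d\mu&&\text{for }i=1,2.\label{E:fubini}
\end{align}
\end{lemma}

\begin{proof}
Let $d=d(x,\cdot)$, $\psi=(4r^2-d^2)_+$ and $\phi=\psi^m$, with $m\geq3$. Hessian comparison gives $\nabla^2d^2\le2g$, so $\phi$ is semiconvex and
\[
\langle E,\nabla^2\phi\rangle\ge m\psi^{m-2}\big(4(m-1)\eps d^2-n\psi\big)R .
\]
Choose $m=m(n,\eps)$ so that the bracket is at least $r^2$ where $d\ge r$. Then \eqref{E:adjoint} with $u=1$ gives $\mu(B(x,\frac32r))\le C\mu(B(x,r))$, which we iterate.

Inequalities \eqref{E:w} and \eqref{E:thetaK} follow from this and Bishop--Gromov. For \eqref{E:fubini}, write out one factor of $w$ and use Fubini's theorem, noting that $w(\cdot,s)$ and $|B(\cdot,\sqrt s)|$ change by a bounded factor over distances $\sqrt s$.
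\end{proof}

\begin{lemma}\label{L:ABP}
There is $\nu=\nu(n,\eps)>0$ such that if $B=B(x,r)$ and $Z\subset B$ is measurable with $|Z|\le\nu|B|$, then $\mu(B)\le2\mu(B\setminus Z)$.
\end{lemma}

\begin{proof}
Let $f\ge0$ be smooth, nonzero and compactly supported in $B$. For $\sigma>0$ put $a=(E+\sigma g)/(R+\sigma)$, so that $\eps g\le a\le g$. Take a smooth domain $D$ with $B(x,2r)\Subset D\subset B(x,3r)$, and solve
\[
\langle a,\nabla^2u\rangle=-f\quad\text{in }D,\qquad u=0\quad\text{on }\partial D .
\]
Then $u\ge0$. We first bound $m=\max u>0$.

Since $M$ is noncompact with $\Ric\ge0$, the Calabi--Yau volume bound gives $\Lambda=\Lambda(n,\eps)$ with $|B(x,\Lambda r)|\ge2(2/\eps)^n|D|$. Let $k=m(\Lambda+3)^{-2}r^{-2}$ and $v=-u/k$. For each $y\in B(x,\Lambda r)$, the function $v+\frac12d(y,\cdot)^2$ is negative where $u=m$ and non-negative on $\partial D$. It therefore attains its minimum at some $z\in D$. There $y=\exp_z\nabla v$ and $g+\nabla^2v\ge0$, so
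\[
\eps(n+\Delta v)\le\langle a,g+\nabla^2v\rangle\le n+f/k .
\]
At such contact points, Riccati comparison bounds the Jacobian of $z\mapsto\exp_z\nabla v$ by $(1+\Delta v/n)^n$; see \cite{Ca,WZ}. By the area formula,
\[
|B(x,\Lambda r)|\le\eps^{-n}\int_D(1+f/k)^n\le(2/\eps)^n\Big(|D|+k^{-n}\int f^n\Big).
\]
Hence $|B|\le|D|\le k^{-n}\int f^n$, and so $m\le Cr^2(\fint_Bf^n)^{1/n}$.

Now let $\phi=(1-d(x,\cdot)^2/4r^2)_+^2$, which satisfies $\nabla^2\phi\ge-r^{-2}g$. By \eqref{E:adjoint},
\[
\int\phi f\,(R+\sigma)\le-\int u\,\langle E+\sigma g,\nabla^2\phi\rangle\le Cmr^{-2}\int_{B(x,2r)}(R+\sigma).
\]
Send $\sigma\to0$, use Lemma \ref{L:doubling}, and let $f$ tend to the indicator function of $Z$ in $L^n$. We obtain $\mu(Z)\le C(|Z|/|B|)^{1/n}\mu(B)$, which proves the lemma.
\end{proof}

The next lemma is local. It says that in an almost Euclidean region, $\mu$ grows strictly faster than the scale-invariant rate $r^{n-2}$. We write $\B(r)\subset\R^n$ for the Euclidean ball about the origin.

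\begin{lemma}\label{L:growth}
Given $m\ge1$, the following holds if $\Lambda$ is sufficiently large and then $\eta$ is sufficiently small. Let $h$ be a smooth metric on $\B(10\Lambda)$ satisfying \eqref{E:pinch} and $(1-\eta)g_{\R^n}\le h\le(1+\eta)g_{\R^n}$. Then its curvature measure satisfies
\[
\mu_h(\B(3m))\ge m^{n-2+\eps}\mu_h(\B(1)).
\]
\end{lemma}

\begin{proof}
All geometric quantities refer to $h$. We write $\Psi$ for any error which, for fixed $m$, tends to zero as first $\eta\to0$ and then $\Lambda\to\infty$. On $\B(10m)$ define
\[
f_j^\pm=d(\pm\Lambda e_j,0)-d(\pm\Lambda e_j,\cdot),\qquad j=1,\dots,n .
\]
These distances are realised by geodesics inside $\B(10\Lambda)$. So $f_j^\pm$ is semiconvex with $\nabla^2f_j^\pm\ge-\Psi h$, and $|f_j^\pm\mp x_j|\le\Psi$.

Let $z\in\B(5m)$ be a point where all the $f_j^\pm$ are differentiable, with unit gradients $v_j^\pm$. Follow the geodesic with initial velocity $v_j^+$ for unit time, to a point $z'$. Then $f_j^+$ increases by $1$, so $|z'-z-e_j|\le\Psi$. By semiconvexity,
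\[
\langle v_k^\pm,v_j^+\rangle\le f_k^\pm(z')-f_k^\pm(z)+\Psi\le\pm\delta_{jk}+\Psi .
\]
Taking $k=j$ shows that $|v_j^++v_j^-|\le\Psi$. Using both signs, we then get $|\langle v_k^+,v_j^+\rangle|\le\Psi$ for $k\ne j$. Consequently the semiconvex function
\[
u=\tfrac14\sum_{j,\pm}\big((f_j^\pm+20m)^2-(20m)^2\big)
\]
satisfies, almost everywhere on $\B(5m)$,
\[
\big|u-\tfrac12|x|^2\big|\le\Psi,\qquad|\nabla u|^2\le2u+\Psi,\qquad\nabla^2u\ge(1-\Psi)h .
\]

Let $\chi$ be smooth and non-increasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $\tau\in[1,m^2]$, the function $\phi=-\int_u^\infty\chi(s/\tau)\,ds$ is semiconvex and compactly supported in $\B(3m)$. So $\int\langle E,\nabla^2\phi\rangle\le0$, that is,
\[
\int\chi(u/\tau)\langle E,\nabla^2u\rangle\le-\int\tau^{-1}\chi'(u/\tau)\,E(\nabla u,\nabla u).
\]
Put $I(\tau)=\int\chi(u/\tau)\,d\mu_h$. As $u\ge1$ wherever $\chi'(u/\tau)\neq0$, \eqref{E:E} gives
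\[
\tfrac{n-2}{2}(1-\Psi)\,I(\tau)\le(1-2\eps)(1+\Psi)\,\tau I'(\tau).
\]
Once $\Psi$ is small we have $\tau I'\ge\frac12(n-2+\eps)I$. Integrate from $1$ to $m^2$, and note that $I(1)\ge\mu_h(\B(1))$ and $I(m^2)\le\mu_h(\B(3m))$.
\end{proof}

\section{Existing results}\label{S:existing}

We use Flower's maximum principle in the following form. It is the case $\gamma=1$, $\beta=\widehat\beta/2$ of \cite[Theorem 1.2]{Fl}, with the dependence on $r$ obtained by scaling.

\begin{theorem}[Flower]\label{T:Flower}
There is a universal $\beta>0$, and for each $n$ and $\alpha$ a constant $c>0$, with the following property. Let $(X^n,g(t))_{t\in[0,T]}$ be a Ricci flow, not necessarily complete, with $\Ric\le\alpha/t$ and $B_{g(0)}(x,r)\Subset X$. Let $\ph$ and $V$ be continuous functions on $X\times[0,T]$ with
\[
\ph(\cdot,0)\le0,\qquad \ph\le e^{\beta r^2/t},\qquad V\le\beta r^2t^{-2},
\]
and suppose that $(\partial_t-\Delta)\ph\le V\ph$, in the barrier sense, wherever $\ph>0$. Then $\ph(x,t)\le e^{-\beta r^2/t}$ for $0<t\le\min\{T,cr^2\}$.
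\end{theorem}

Hochard's conformal completion \cite[Corollary IV.1.2]{Ho} and Shi's existence theorem \cite{Shi} give the next statement; see also \cite{ST,LT3}.

\begin{lemma}\label{L:extend}
There are $\alpha_n,\Lambda_n>0$ such that the following holds. If $(X^n,h)$ is a Riemannian manifold with $|\Rm|\le\ell^{-2}$, then on $\{x:B_h(x,\ell)\Subset X\}$ there is a Ricci flow for $t\in[0,\alpha_n\ell^2]$ which starts at $h$ and satisfies $|\Rm|\le\Lambda_n\ell^{-2}$.
\end{lemma}

\begin{lemma}[Cheeger--Colding {\cite[\S6]{CC}}]\label{L:CC}
For each $\psi>0$ there is $\zeta=\zeta(n,\psi)>0$ as follows. Suppose that $M^n$ is complete with $\Ric\ge0$, that $d(x,q_\pm)\ge r/\zeta$, and that $d(q_-,x)+d(x,q_+)-d(q_-,q_+)\le\zeta r$. Then there is a harmonic function $u$ on $B(x,2r)$ with
\[
\fint_{B(x,r)}\Big(\big||\nabla u|^2-1\big|+r^2\Ric(\nabla u,\nabla u)\Big)\le\psi .
\]
\end{lemma}

The Ricci term here comes from integrating Bochner's formula for $|\nabla u|^2-1$ against the cutoff function of \cite[Theorem 6.33]{CC}. Next we need the local form of the fibration theorem \cite{Fu,CFG}, for a one-dimensional limit.

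\begin{theorem}[Fukaya]\label{T:Fukaya}
Let $(X_i^n,h_i)$ have uniformly bounded curvature, with $B_{h_i}(x_i,1)\Subset X_i$. Suppose that $(B_{h_i}(x_i,1),x_i)$ converges to $((-1,1),0)$ in the Gromov--Hausdorff sense. Then for large $i$, some open set $U_i\supset B_{h_i}(x_i,\frac12)$ is a fibre bundle over an open interval. The fibres are closed connected infranilmanifolds whose diameters tend to zero.
\end{theorem}

\begin{theorem}[Petrunin--Tuschmann {\cite[Theorem A]{PT}}]\label{T:PT}
Let $(M^n,h)$, $n\ge3$, be complete and noncompact, with a single end that is simply connected at infinity. Suppose that $|\Rm|=o(d_h(p,\cdot)^{-2})$, and that $(M,r^{-2}h,p)$ converges to a metric cone as $r\to\infty$. Then this cone is $\R^n$, or else $n=4$ and it is $\R^3$ or $\R\times[0,\infty)$. In particular, it contains a line.
\end{theorem}

Finally, we recall some consequences of Toponogov's theorem \cite{BBI,GS}. Let $M$ be complete and noncompact with $\sec\ge0$, and let $p\in M$.
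\begin{itemize}
\item[(A)] As $r\to\infty$, $(M,r^{-2}g,p)$ converges to a metric cone $(\mathcal C,o)$. If $\mathcal C$ contains a line, then $M$ splits off a line.
\item[(B)] For each $x$ there is a point $q$ with $d(x,q)=(1+o(1))d(p,x)$ and comparison angle $\widetilde\angle\,pxq=\pi-o(1)$, as $d(p,x)\to\infty$.
\item[(C)] For large $s_0$, there is a homeomorphism $\{d(p,\cdot)>s_0\}\cong\Sigma\times(s_0,\infty)$ whose second component is $d(p,\cdot)$.
\end{itemize}

\section{Smoothing by Ricci flow}\label{S:flow}

We return to the setting of \S\ref{S:measure}. The first result smooths $g$ at any scale on which $\K$ is small. It allows collapsing, and its curvature estimate is linear in the initial curvature.

\begin{theorem}\label{T:flow}
There are $\kappa_0,L_0,C>0$, depending only on $n$ and $\eps$, as follows. Let $\rho:M\to[0,\infty)$ be $1$-Lipschitz, with $\K(x,\rho(x))\le\kappa_0$ for all $x$. Then there is a smooth Ricci flow with $g(0)=g$ on
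\[
\mathcal P=\{(x,t):t\ge0,\ L_0\sqrt t<\rho(x)\},
\]
such that for $t>0$,
\begin{gather}
|\Rm|(x,t)\le C\big(w(x,t)+t^2\rho(x)^{-6}\big),\label{E:Rm}\\
e^{-C\omega}g\le g(t)\le e^{C\omega}g,\qquad\text{where }\omega=\K(x,\sqrt t)+t^3\rho(x)^{-6}.\label{E:equiv}
\end{gather}
\end{theorem}

\begin{proof}
Inequality \eqref{E:equiv} follows by integrating \eqref{E:Rm}. Assume for now that $\rho$ has bounded support. Put $C_1=64\Lambda_n$. We will choose large constants $\Lambda$, $A$, $D\ge4$ and $L$, and then a small $\kappa_0$, in this order. Take any $r_0>0$ such that $|\Rm(g)|\le r_0^{-2}$ on $\{\rho>0\}$, and set $t_{-1}=0$ and
\[
r_k=D^kr_0,\qquad t_k=(r_k/L)^2,\qquad\Omega_k=\{\rho>r_k\},\qquad e_k=r_k^4\rho^{-6}.
\]
We inductively construct a Ricci flow on $\bigcup_k\Omega_k\times[0,t_k]$, starting at $g$, such that on $\Omega_k\times(t_{k-1},t_k]$,
\begin{align}
|\Rm|&\le C_1r_k^{-2},\label{E:crude}\\
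|\Rm|&\le A(w+e_k).\label{E:fine}
\end{align}

\medskip\noindent\textbf{Step 1 -- Extending the flow.}
For $k=0$, apply Lemma \ref{L:extend} to $g$ on $\{\rho>0\}$ with $\ell=r_0/8$. If $L^2\ge64/\alpha_n$, this gives a flow on $\Omega_0\times[0,t_0]$ satisfying \eqref{E:crude}.

Suppose that \eqref{E:crude} holds up to stage $k$, and \eqref{E:fine} up to stage $k-1$. On $\Omega_j$ we have $t_je_j=L^{-2}(r_j/\rho)^6\le L^{-2}$. So on $\Omega_k$,
\[
\int_0^{t_k}|\Rm|\,dt\le A\kappa_0+(2A+C_1)L^{-2}.
\]
For $L$ large and $\kappa_0$ small, it follows that on $\Omega_k\times(0,t_k]$,
\begin{equation}\label{E:basic}
\tfrac12g\le g(t)\le2g,\qquad t|\Rm|\le C_1L^{-2}\le1 .
\end{equation}
In Step 2 we prove \eqref{E:fine} at stage $k$. Granting this, \eqref{E:thetaK} shows that on $\{\rho>r_{k+1}/4\}$, at time $t_k$,
\[
|\Rm|\le A\big(C\kappa_0L^2D^2+4^6D^{-4}\big)r_{k+1}^{-2}\le r_{k+1}^{-2},
\]
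provided $D$ is large and $\kappa_0$ is small. Apply Lemma \ref{L:extend} to $g(t_k)$ on this set, with $\ell=r_{k+1}/8$. By \eqref{E:basic}, the new flow is defined on $\Omega_{k+1}$. It lasts until time $t_{k+1}$ and satisfies \eqref{E:crude} at stage $k+1$.

\medskip\noindent\textbf{Step 2 -- Improving the curvature bound.}
Let $A'\geq A$ be the least constant such that $|\Rm|\le A'(w+e_k)$ on $\Omega_k\times(t_{k-1},t_k]$. It is finite because $\rho$ is bounded. Since $e_j\le e_k$ for $j\le k$, the same bound holds on $\Omega_k\times(0,t_k]$. We must show that $A'=A$.

Where $\rho\le4r_k$, \eqref{E:crude} gives $|\Rm|\le4^6C_1e_k$, so we require $A\ge4^6C_1$. Now fix $x$ with $\rho(x)>4r_k$, and $t\in(t_{k-1},t_k]$. Put
\[
W=w(x,t)+e_k(x),\qquad B_\lambda=B(x,\lambda\sqrt t).
\]
If $L\ge3\Lambda$, then $\rho\ge\frac34\rho(x)$ on $B_{3\Lambda}$. So on this ball, which lies in $\Omega_k$, we have $e_k\le Ce_k(x)$ and $\K(\cdot,\sqrt t)\le\kappa_0$.

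Choose a smooth domain $G$ with $B_\Lambda\Subset G\subset B_{2\Lambda}$, and a cutoff $0\le\chi\le1$, compactly supported in $G$ and equal to $1$ on $B_\Lambda$. Fix $c_n$ such that $|\Rm(g)|\le c_nR_g$, and such that along the flow
\[
(\partial_s-\Delta)|\Rm|\le R|\Rm|+c_n|\Rm|^2\qquad\text{wherever }\Rm\neq0.
\]
Let $U\ge0$ solve the following linear problem on $G\times[0,t]$, in which $\Delta$, $R$ and $\Rm$ refer to $g(s)$:
\[
(\partial_s-\Delta)U=RU+c_n\chi|\Rm|^2,\qquad U(\cdot,0)=c_n\chi R_g,\qquad U|_{\partial G}=0 .
\]

\begin{claim}\label{C:U}
There is $C_\Lambda=C(n,\eps,\Lambda)$ such that
\[
U(x,t)\le C_\Lambda\big(1+A^2(\kappa_0+L^{-2})+A'L^{-2}\big)W .
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{C:U}]
The term $RU$ cancels the derivative of the volume form. Using \eqref{E:basic}, we get
\[
\sup_{s\le t}\int_GU(\cdot,s)\le C\mu(B_{2\Lambda})+C\int_0^t\!\int_{B_{2\Lambda}}|\Rm|^2 ,
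\]
with integrals taken with respect to $g$. By Lemma \ref{L:doubling}, $\mu(B_{3\Lambda})\le C_\Lambda|B_1|\,w(x,t)$.

For $s\le t_{k-1}$ we use $|\Rm|^2\le2A^2(w^2+e_k^2)$. By \eqref{E:fubini},
\[
\int_0^t\!\int_{B_{2\Lambda}}w^2\le C\int_{B_{3\Lambda}}\K(\cdot,\sqrt t)\,d\mu\le C_\Lambda\kappa_0|B_1|W,
\qquad
\int_0^t\!\int_{B_{2\Lambda}}e_k^2\le C_\Lambda L^{-2}|B_1|W .
\]
For $s>t_{k-1}$ we use $|\Rm|^2\le C_1r_k^{-2}A'(w+e_k)$. By \eqref{E:fubini} with $i=1$, these times contribute at most $C_\Lambda A'L^{-2}|B_1|W$.

On $B_1\times[t/2,t]$, \eqref{E:w} and \eqref{E:basic} give $t|\Rm|^2\le CA'L^{-2}W$. On this set $|\Rm|\le2/t$, and $g(s)$ is uniformly equivalent to $g$, which has $\Ric\ge0$. Moser iteration with the scale-invariant Sobolev inequality of \cite{SC} therefore gives
\[
U(x,t)\le C\sup_{s\in[t/2,t]}\fint_{B_1}U(\cdot,s)+Ct\sup_{B_1\times[t/2,t]}|\Rm|^2 ,
\]
and the claim follows.
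\end{proof}

On $B_\Lambda\times[0,t]$, the function $\ph=|\Rm|-U$ is initially non-positive, and it satisfies $(\partial_s-\Delta)\ph\le R\ph$ wherever it is positive. By \eqref{E:w},
\[
\ph(y,s)\le CA'\Lambda^{2N}W\,(t/s)^N\le CA'\Lambda^{2N}W\,e^{Nt/s}.
\]
Also, $\Ric$ and $R$ are bounded above by $C(n)/s$. So for $\Lambda$ large, Theorem \ref{T:Flower} applies to $\ph/(CA'\Lambda^{2N}W)$ with $r=\Lambda\sqrt t/2$. It gives
\[
\ph(x,t)\le CA'\Lambda^{2N}e^{-\beta\Lambda^2/4}\,W .
\]
Fix $\Lambda$ so large that this is at most $A'W/4$, and set $A=\max\{4C_\Lambda,4^6C_1\}$. Take $L$ large and $\kappa_0$ small enough that $A^2(\kappa_0+L^{-2})\le1$ and $C_\Lambda L^{-2}\le1/4$. With Claim \ref{C:U}, we obtain
\[
|\Rm|(x,t)\le\tfrac12(A+A')W .
\]
Thus $A'\le\frac12(A+A')$, which proves \eqref{E:fine}.

\medskip\noindent\textbf{Step 3 -- Passing to a limit.}
Let $L_0=DL$. The flow is defined wherever $\rho>\max\{r_0,L_0\sqrt t\}$, and there it satisfies
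\[
|\Rm|\le A\big(w+\max\{r_0,L_0\sqrt t\}^4\rho^{-6}\big).
\]
For general $\rho$, fix $p\in M$ and apply this to $\min\{\rho,(i-d(p,\cdot))_+\}$, with $r_0=r_0(i)\to0$. Since $w$ is locally bounded up to $t=0$, the resulting flows have uniformly bounded curvature on compact subsets of $\mathcal P$. They all start at $g$. By Shi's local derivative estimates, in the form which holds up to the initial time, a subsequence converges smoothly on $\mathcal P$ to the required flow.
\end{proof}

We now use the flow to unwrap a possibly collapsed ball, so that Lemma \ref{L:growth} can be applied.

\begin{lemma}\label{L:decay}
There are $\kappa_1,C_0>0$, depending only on $n$ and $\eps$, such that if $\K(\cdot,r)\le\kappa_1$ on $B(x,r)$, then $\K(x,r)\le C_0\theta(x,r)$.
\end{lemma}

\begin{proof}
Scale so that $r=1$, and apply Theorem \ref{T:flow} with $\rho=(1-d(x,\cdot))_+$. At time $t=\kappa_1^{1/3}$, on $B(x,\frac12)$, inequalities \eqref{E:thetaK}, \eqref{E:Rm} and \eqref{E:equiv} give
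\[
|\Rm|\le C\kappa_1^{2/3},\qquad e^{-C\kappa_1}g\le g(t)\le e^{C\kappa_1}g .
\]
Let $\pi:\B(\frac14)\to M$ be the exponential map of $g(t)$ at $x$, and let $h=\pi^*g$ be the pullback of the \emph{initial} metric. Then $h$ satisfies \eqref{E:pinch}. By Rauch comparison, $h$ is as close as we like to the Euclidean metric in $C^0$ once $\kappa_1$ is small.

We compare averages upstairs and downstairs as in \cite{KW}. For $s\le1/100$ let $\widetilde B_s=B_h(0,s)$, and let $J$ be the largest number of preimages in $\widetilde B_s$ of a point of $B(x,s)$. By lifting paths of length less than $2s$, we see that every point of $B(x,s)$ has at least $J$ preimages in $\widetilde B_{3s}$. Hence
\[
\mu_h(\widetilde B_s)\le J\mu(B(x,s))\le\mu_h(\widetilde B_{3s}).
\]
The same inequalities hold for volume, so $J|B(x,s)|$ is comparable to $s^n$. Therefore
\[
c\,s^{2-n}\mu_h(\widetilde B_s)\le\theta(x,s)\le Cs^{2-n}\mu_h(\widetilde B_{3s}).
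\]

Given $m$, take $\Lambda\ge10m$ as in Lemma \ref{L:growth}, and put $s=1/(40\Lambda)$. For $\kappa_1$ small, that lemma applies to $h$ after rescaling, and gives
\[
\theta(x,s/4)\le Cs^{2-n}\mu_h(\B(s))\le Cm^{-\eps}(ms)^{2-n}\mu_h(\B(3ms))\le Cm^{-\eps}\theta(x,4ms).
\]
Fix $m$ so that the last coefficient is at most $1/2$. The hypothesis of the lemma remains true when $r$ is decreased, so we may iterate. With \eqref{E:w}, this gives $\theta(x,r')\le C(r'/r)^c\,\theta(x,r)$ for all $r'\le r$. The result follows, since $\K(x,r)=2\int_0^r\theta(x,r')\,dr'/r'$.
\end{proof}

\begin{theorem}\label{T:Morrey}
There is $\delta_0=\delta_0(n,\eps)>0$ such that if $\theta(y,s)\le\delta_0$ for all $y\in B(x,3r)$ and $s\le r$, then $\K(x,r)\le C_0\theta(x,r)$.
\end{theorem}

\begin{proof}
Take $\delta_0=\kappa_1/(C_0+2)$, and put $r_j=2^{-j}r$ and $B_j=B(x,3r-2r_j)$. We show that $\K(\cdot,r_j)\le\kappa_1$ on $B_j$ for every $j\ge0$. This holds for large $j$, because $R$ is bounded on $B(x,4r)$.

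Suppose that it holds for $j+1$, and let $y\in B_j$. Then $B(y,r_{j+1})\subset B_{j+1}$, so Lemma \ref{L:decay} gives $\K(y,r_{j+1})\le C_0\delta_0$. Hence $\K(y,r_j)\le C_0\delta_0+\delta_0\log4\le\kappa_1$. The case $j=0$ is the hypothesis of Lemma \ref{L:decay}.
\end{proof}

\section{Main result}\label{S:main}

\begin{proof}[Proof of Theorem \ref{T:main}]
Suppose that $M$ is noncompact and not flat. Then $R>0$ at some point, where by \eqref{E:pinch} all sectional curvatures are positive. By Perelman's soul theorem \cite{Pe}, $M$ is diffeomorphic to $\R^n$, and so is simply connected at infinity. Moreover $M$ does not split off a line, so by (A) its asymptotic cone $\mathcal C$ contains no line. Fix $p\in M$ and write $|x|=d(p,x)$.

\medskip\noindent\textbf{Step 1 -- A Ricci flow near infinity.}

\begin{claim}\label{C:far}
For each $\delta_1>0$ there are $\eta,s_1>0$ such that $\theta(x,r)\le\delta_1$ whenever $|x|\ge s_1$ and $r\le\eta|x|$.
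\end{claim}

\begin{proof}[Proof of Claim \ref{C:far}]
Let $\psi>0$ be small, take $\zeta$ from Lemma \ref{L:CC}, and put $\eta=\zeta/2$. Take $q$ as in (B), and let $q_\pm$ be the points at distance $r/\zeta$ from $x$ on minimising geodesics to $p$ and $q$. By the monotonicity of comparison angles, $\widetilde\angle\,q_-xq_+\ge\widetilde\angle\,pxq$. So Lemma \ref{L:CC} applies once $|x|$ is large, for all $r\le\eta|x|$ simultaneously.

With $u$ from that lemma, the set $Z=\{|\nabla u|^2<1/2\}\cap B$, where $B=B(x,r)$, has $|Z|\le2\psi|B|$. If $2\psi\le\nu$, Lemma \ref{L:ABP} gives
\[
\mu(B)\le2\mu(B\setminus Z)\le\frac4\eps\int_B\Ric(\nabla u,\nabla u)\le\frac{4\psi}{\eps r^2}|B| .\qedhere
\]
\end{proof}

By Claim \ref{C:far} and Theorem \ref{T:Morrey}, there are $\eta_0\in(0,1)$ and $s_0>0$ such that
\begin{equation}\label{E:far}
\K(x,r)\le C_0\theta(x,r)\le\kappa_0\qquad\text{whenever }|x|\ge s_0\text{ and }r\le\eta_0|x| .
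\end{equation}
Let $g(t)$ be the flow given by Theorem \ref{T:flow} for $\rho(x)=\eta_0(|x|-s_0)_+$. From here on, constants may also depend on $\eta_0$.

\medskip\noindent\textbf{Step 2 -- The cone $\mathcal C$ is not a ray.}
Suppose that it is. Take points $x_i$ with $s_i=|x_i|\to\infty$, and let $t_i=(\eta s_i)^2$, with $\eta>0$ fixed and small. On $\{s_i/2<|x|<2s_i\}$ the metric $g(t_i)$ is defined. By \eqref{E:Rm}, \eqref{E:equiv} and \eqref{E:far}, it is uniformly equivalent to $g$ and has $|\Rm|\le C(\eta)s_i^{-2}$.

Near $x_i$, a subsequence of the metrics $s_i^{-2}g(t_i)$ therefore converges to a length space which is bi-Lipschitz to an open interval, and hence is an interval. By Theorem \ref{T:Fukaya} there is $c>0$ such that, for large $i$, the ball $B(x_i,cs_i)$ lies in an open set $U_i\cong F_i\times\R$. Here $F_i$ is the fibre through $x_i$, an infranilmanifold of dimension $n-1$ and of diameter $o(s_i)$.

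Since $\mathcal C$ is a ray, for large $i$ the annulus $\mathcal A_i=\{\,\big||x|-s_i\big|<cs_i/4\,\}$ satisfies
\[
F_i\subset\mathcal A_i\subset B(x_i,cs_i)\subset U_i .
\]
By (C), $\mathcal A_i$ is simply connected, because $M$ is simply connected at infinity. The isomorphism $\pi_1(F_i)\to\pi_1(U_i)$ thus factors through the trivial group. This is impossible, as $\pi_1(F_i)$ is infinite.

\medskip\noindent\textbf{Step 3 -- We have $\theta(p,r)\to0$ as $r\to\infty$.}
As $\mathcal C$ is not a ray and contains no line, there are $\xi,\xi'\in\mathcal C$ at unit distance from $o$ which subtend an angle in $(0,\pi)$. Fix $b\in(0,1/10)$ such that the angles at $o$ between $\xi'$ and points of $\overline B(\xi,2b)$ are bounded away from $0$ and $\pi$. Then fix $b'\in(0,1/100)$ such that
\begin{equation}\label{E:b}
(1-2b')^{2n}(1+10b'/b)^{-n}>1-\nu .
\end{equation}
For large $r$, let $x_0,q\in M$ approximate $\xi,\xi'$ at scale $r$, and let $B=B(x_0,br)$. Below, $o(\cdot)$ refers to $r\to\infty$ and is uniform in $x\in B$.

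For $x\in B$, let $\sigma_x:[0,1]\to M$ be a minimising geodesic from $x$ to $q$. Write $\ell$ for its length, and put $h(s)=\frac12|\sigma_x(s)|^2$. Then $h-\frac12\ell^2s^2$ is concave. Along a minimising geodesic in $\mathcal C$, the corresponding function is affine, and the quantity corresponding to $2h\ell^2-(h')^2$ is constant. For a geodesic from $z$ to $\xi'$, this constant is $d(o,z)^2\sin^2\angle zo\xi'$. Concave functions which converge to an affine function have locally uniformly convergent derivatives. So, for some $c>0$ independent of $r$ and $x$,
\begin{equation}\label{E:h}
\int_{b'}^{2b'}(\ell^2-h'')\,ds=o(r^2),\qquad 2h\ell^2-(h')^2\ge cr^4\quad\text{a.e. on }[b',2b'] .
\end{equation}
Here $h''$ denotes the second derivative in the almost everywhere sense.

Suppose that $h$ is twice differentiable at $s$. Let $\gamma:[0,1]\to M$ be a minimising geodesic from $p$ to $\sigma_x(s)$, and let $V$ be parallel along $\gamma$ with $V(1)=\sigma_x'(s)$. Then $|V\wedge\gamma'|^2=2h\ell^2-(h')^2$. The second variation of energy in the direction $\tau V(\tau)$, together with \eqref{E:pinch}, gives
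\[
\ell^2-h''(s)\ge\eps\,|V\wedge\gamma'|^2\int_0^1\tau^2R(\gamma(\tau))\,d\tau .
\]
Write $F_{s,\tau}(x)=\gamma(\tau)$. This is a contraction towards $q$ followed by a contraction towards $p$, so it is defined almost everywhere and Bishop--Gromov gives $|F_{s,\tau}(Z)|\ge(1-s)^n\tau^n|Z|$. By \eqref{E:h} and Fubini's theorem, we may choose $s\in[b',2b']$ and $\tau\in[1-b',1]$ such that
\[
\fint_BR(F_{s,\tau}(x))\,dx=o(r^{-2}).
\]

By Chebyshev's inequality, there is $Z\subset B$ with $|Z|=(1-o(1))|B|$ such that $R=o(r^{-2})$ uniformly on $F_{s,\tau}(Z)$. This image lies in $B'=B(x_0,(b+10b')r)$, and $|B'|\le(1+10b'/b)^n|B|$. By \eqref{E:b}, its complement in $B'$ has volume at most $\nu|B'|$ when $r$ is large. Lemma \ref{L:ABP} now gives $\mu(B')=o(r^{-2})|B'|$. By Lemma \ref{L:doubling}, it follows that $\theta(p,r)\to0$.

\medskip\noindent\textbf{Step 4 -- An asymptotically flat metric.}
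By Step 3 we can choose $\eta_j\to0$, with $\frac12\eta_j\le\eta_{j+1}\le\eta_j$, so slowly that
\[
\omega_j:=\eta_j^{-2N}\theta(p,2^j)+\eta_j^4\longrightarrow0 .
\]
Put $t_j=\eta_j^24^j$, so that $t_j\le t_{j+1}\le4t_j$. For large $j$, the flow is defined on $\{2^{j-1}\le|x|\le2^{j+2}\}\times[0,4t_j]$. On this annulus, for $t\in[t_j/2,4t_j]$, inequalities \eqref{E:w} and \eqref{E:Rm} give
\[
w\le C\omega_j4^{-j},\qquad|\Rm|\le C\omega_j4^{-j}.
\]
By \eqref{E:equiv} and \eqref{E:far}, we also have $g(t)=(1+o(1))g$ there, as $j\to\infty$.

Shi's estimates now give $|\nabla^m\Rm|\le C(m)\omega_j4^{-j}t_j^{-m/2}$ on $\{\frac342^j\le|x|\le3\cdot2^j\}\times[t_j,t_{j+1}]$. Integrating the flow equation, we find that $H_j=g(t_{j+1})-g(t_j)$ satisfies
\[
|\nabla^mH_j|\le C\omega_j4^{-j}t_j^{1-m/2},\qquad m=0,1,2,
\]
with respect to $g(t_j)$.

There is a smooth function $\chi_j$, with values in $[0,1]$, which vanishes where $|x|\le\frac542^j$, equals $1$ where $|x|\ge\frac742^j$, and has $|\nabla^m\chi_j|_{g(t_j)}\le Ct_j^{-m/2}$ for $m\le2$. To construct it, average a Lipschitz cutoff over tangent balls of radius $c\sqrt{t_j}$, using the exponential map of $g(t_j)$. This requires no injectivity radius bound. For all large $j$, define
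\[
g'=g(t_j)+\chi_jH_j\qquad\text{on }\{2^j\le|x|\le2^{j+1}\},
\]
and extend $g'$ to a smooth metric over the remaining compact set.

The estimates above give $|\Rm(g')|\le C\omega_j4^{-j}$ on the $j$-th annulus, and $g'=(1+o(1))g$ at infinity. So $g'$ is complete, $|\Rm(g')|=o(d_{g'}(p,\cdot)^{-2})$, and $(M,r^{-2}g',p)$ converges to $\mathcal C$ as $r\to\infty$. Since $M$ is diffeomorphic to $\R^n$, Theorem \ref{T:PT} shows that $\mathcal C$ contains a line. This contradiction completes the proof.
\end{proof}

\end{document}
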